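\documentclass{amsart}
\usepackage{amsmath,amssymb}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{example}[theorem]{Example}

\newcommand{\PP}{\mathbb{P}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cA}{\mathcal{A}}
\DeclareMathOperator{\Amp}{Amp}
\DeclareMathOperator{\Nef}{Nef}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Id}{Id}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Int}{int}

\begin{document}

\title{Realizability of integral classes in homogeneous varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X$ be a complex projective homogeneous variety, and let $\cR$ be the closure of the union of the rays spanned by classes of irreducible $k$-dimensional subvarieties. We prove that, in any closed cone lying in the interior of $\cR$, all but finitely many integral classes are represented by irreducible subvarieties. If $2k<\dim X$, these subvarieties can be chosen smooth. We also prove that the boundary of $\cR$ has measure zero. Hence the integral, rational and real forms of the realization problem have the same answer outside a set of density zero.
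\end{abstract}

\maketitle

\section{Introduction}

Let $X$ be a complex projective variety of dimension $n$ on which a connected algebraic group acts transitively. Fix an integer $0<k<n$, and let $\Lambda$ be the lattice of $k$-cycles on $X$ modulo numerical equivalence. For a flag variety, such as a Grassmannian or a product of projective spaces, $\Lambda=H_{2k}(X,\ZZ)$. A class in $\Lambda$ is {\em realizable} if it is the class of a reduced and irreducible subvariety. It is {\em smoothly realizable} if this subvariety can be chosen smooth. Let $\cR\subset\Lambda_\RR$ be the closure of the set of nonnegative real multiples of realizable classes. This cone is not convex in general.

The realization problem, called the algebraic Steenrod problem in \cite{HHMWW}, has three forms. Over $\ZZ$ one asks for the realizable classes, over $\mathbb{Q}$ for the classes proportional to realizable ones, and over $\RR$ for the cone $\cR$ (see the survey \cite{huh:volume}). Huh \cite{huh:milnor} solved the rational problem for products of two projective spaces. Huang, Huh, Micha\l ek, Wang and Wang \cite{HHMWW} solved it for surfaces in $(\PP^1)^4$ and in $(\PP^m)^s$, $m\geq 2$. The integral problem has a different answer. It has been solved only in special cases, which include $\PP^2\times\PP^2$ \cite{huh:planes}, some classes in Grassmannians \cite{coskun-ross}, and multiples of Schubert classes in cominuscule varieties \cite{coskun-robles}. This leaves the question of how far apart the three problems are. To our knowledge, it was not known in general that a rational class in the interior of $\cR$ has even one realizable multiple.

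The question of smooth representatives goes back to Borel and Haefliger \cite{borel-haefliger}. Extending work of Hironaka \cite{hironaka}, Koll\'ar and Voisin \cite{kollar-voisin} proved that, for $2k<n$, every $k$-cycle on a smooth projective $n$-fold is rationally equivalent to an integral combination of smooth subvarieties. The coefficients may be negative, so their theorem does not say which classes contain a smooth subvariety.

We answer both questions away from the boundary of $\cR$, for every homogeneous variety. No description of $\cR$ is needed.

\begin{theorem}\label{main}
Let $X$ be a projective homogeneous variety of dimension $n$ and let $0<k<n$. Let $K\subset \Lambda_\RR$ be a closed cone such that $K\setminus\{0\}$ lies in the interior of $\cR$.
\begin{enumerate}
\item The cone $\cR$ is the closure of its interior, and its boundary has Lebesgue measure zero.
\item All but finitely many classes in $K\cap\Lambda$ are realizable.
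\item If $2k<n$, then all but finitely many classes in $K\cap\Lambda$ are smoothly realizable.
\end{enumerate}
\end{theorem}

In particular, every sufficiently large multiple of an integral class in the interior of $\cR$ is realizable. The theorem also gives an asymptotic count. Fix a projective embedding of $X$, let $\rho$ be the rank of $\Lambda$, and normalize Lebesgue measure so that $\Lambda$ has covolume one. Put $\cR_1=\{\xi\in\cR \mid \deg\xi\leq 1\}$.

\begin{corollary}\label{cor-count}
We have $\vol(\cR_1)>0$, and the number of realizable classes of degree at most $d$ is $(1+o(1))\vol(\cR_1)\,d^{\rho}$ as $d\to\infty$. The realizable classes have density one in $\cR\cap\Lambda$. If $2k<n$, the same statements hold for smoothly realizable classes.
\end{corollary}

Thus, below the middle dimension, almost every class that contains an irreducible subvariety contains a smooth irreducible one. For products of projective spaces, the theorem shows that every rational point in the interior of the space of volume polynomials is a realizable volume polynomial (Example \ref{ex-volume}).

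Exceptional classes do occur in the interior, and the theorem fails on the boundary (Examples \ref{ex-products} and \ref{ex-boundary}). We do not determine $\cR$ itself, and our proof gives no bound on the number of exceptions.

The proof uses three constructions. The first is Bertini's Theorem on a variety of dimension $k+1$ mapping to $X$. If the divisors on this variety generate $\Lambda$, then its very ample divisors realize all large classes in an open cone.

The second construction produces enough of these varieties. We approximate the diagonal of $X\times X$ by ample divisors on one variety of dimension $n+1$, and we apply the resulting correspondences to all subvarieties of $X$. This gives operators, arbitrarily close to the identity, that send $\cR\setminus\{0\}$ into the union of the open cones from the first construction. Bertini's Theorem in one dimension higher and transport by correspondences are used in \cite{coskun-robles} for Schubert classes. Correspondences acting on volume polynomials are studied in \cite{GHMSW}. Operators close to the identity that move a cone into its interior appear in the work of Nuij \cite{nuij} and of Br\"and\'en and Huh \cite{branden-huh}.

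The third construction replaces divisors by complete intersections on a smooth variety that is flat over $X$. It combines two lemmas of Koll\'ar and Voisin with an arithmetic argument that keeps the whole lattice $\Lambda$ available.

In \S\ref{sec-prelim}, we fix notation, collect standard facts and give examples. In \S\ref{sec-constructions}, we carry out the three constructions and deduce Theorem \ref{main} and Corollary \ref{cor-count}.

\section{Preliminaries}\label{sec-prelim}

This section contains the facts about divisors, homogeneous varieties and correspondences that we need.

Varieties are complex, reduced and irreducible. A {\em cone} is a set stable under multiplication by positive real numbers. Resolutions of singularities are projective and are isomorphisms over the smooth locus. They can be chosen equivariant for the action of an algebraic group \cite[3.9.1 and 3.36]{kollar}. We use Bertini's Theorem in the form of \cite[6.3]{jouanolou}.

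\subsection{Divisors.}
Let $Y$ be a smooth projective variety. We write $N^1(Y)$ for its lattice of divisors modulo numerical equivalence, and $\Amp(Y)\subset\Nef(Y)\subset N^1(Y)_\RR$ for the ample and nef cones. If $A$ is very ample, set
$$A_Y=K_Y+(\dim Y+2)A.$$
By Kodaira vanishing and Castelnuovo--Mumford regularity, a divisor $D$ is very ample whenever $D-A_Y$ is nef \cite[1.8.23]{lazarsfeld}.

\begin{lemma}\label{lem-lift}
Let $\Phi:N^1(Y)_\RR\to\Lambda_\RR$ be a surjective linear map.
\begin{enumerate}
\item The cone $\Phi(\Amp(Y))$ is the interior of $\Phi(\Nef(Y))$.
\item Suppose that $\Phi(N^1(Y))=\Lambda$. Then every nonzero $\xi\in\Phi(\Amp(Y))$ lies in an open cone in which all but finitely many classes of $\Lambda$ have the form $\Phi(D)$ with $D$ very ample.
\end{enumerate}
\end{lemma}

\begin{proof}
The map $\Phi$ is open, so $\Phi(\Amp(Y))$ is open. If $\xi$ is interior to $\Phi(\Nef(Y))$, then $\xi-\epsilon\Phi(A)$ is the image of a nef class for small $\epsilon>0$. Hence $\xi$ is the image of an ample class. This proves (1).

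For (2), write $\xi=\Phi(\alpha)$ with $\alpha$ ample. Choose norms and a homomorphism $s:\Lambda\to N^1(Y)$ with $\Phi\circ s=\Id$. For $\eta\neq0$, put $t=|\eta|/|\xi|$. The condition $|\eta-t\xi|<\epsilon t$ defines an open cone containing $\xi$. Given an integral class $\eta$ in this cone, round the coordinates of $t\alpha$ to obtain $\alpha_t\in N^1(Y)$, and set
$$D=\alpha_t+s(\eta-\Phi(\alpha_t)).$$
Then $\Phi(D)=\eta$ and $|D-t\alpha|\leq c(1+\epsilon t)$, where $c$ does not depend on $\eta$ or $\epsilon$. If $\epsilon$ is small and $t$ is large, then $(D-A_Y)/t$ is close enough to $\alpha$ to be ample. Hence $D$ is very ample.
\end{proof}

\subsection{Homogeneous varieties.}\label{sec-homogeneous}
By \cite{borel-remmert}, $X$ is the product of an abelian variety $X_0$ and a flag variety $G_0/P$ with $G_0$ semisimple. Either factor may be a point. Put $G=X_0\times G_0$. Since $G$ is connected, it acts trivially on $\Lambda$.

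Taking the closure of $G_0$ in $\PP(\End(E)\oplus\CC)$, for a faithful representation $E$, we obtain a projective variety $\overline{G}$ that contains $G$ as a dense open subset and to which left translation extends. Fix a very ample divisor $h$ on $\overline{G}$. Let $U\subset G$ be the product of $X_0$ with the unipotent radical of a parabolic subgroup opposite to $P$. The group $U$ acts simply transitively on a dense open subset $X^\circ\subset X$.

Let $V\to X$ and $Y\to X$ be morphisms of varieties. Kleiman's Transversality Theorem \cite{kleiman} states that, after the first morphism is composed with a general element of $G$, the fiber product $V\times_XY$ is empty or has pure dimension $\dim V+\dim Y-n$. If $V$ and $Y$ are smooth, then the two morphisms are transverse and the fiber product is smooth.

For the rest of the paper, fix
\begin{itemize}
\item distinct $k$-dimensional subvarieties $Z_1,\dots,Z_r$, with $r\geq2$, whose classes generate $\Lambda$;
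\item distinct subvarieties $Z'_1,\dots,Z'_{r'}$ of codimension $k$ such that the linear forms $\xi\mapsto Z'_a\cdot\xi$ span the dual of $\Lambda_\RR$.
\end{itemize}
After translating them, we may assume that they all meet $X^\circ$.

Each $Z'_a$ is a component of a complete intersection of $k$ hypersurface sections, and effective cycles on $X$ intersect nonnegatively. Hence $0\leq Z'_a\cdot\xi\leq c\deg\xi$ for all $\xi\in\cR$ and some constant $c$. It follows that $\cR_1$ is compact and that the degree is positive on $\cR\setminus\{0\}$.

\subsection{Correspondences.}
By a {\em correspondence of relative dimension $\ell$} we mean a smooth projective variety $C$ of dimension $n+\ell$ with two morphisms $p,q:C\to X$, such that $p$ is surjective with irreducible general fiber. Classes $D_1,\dots,D_\ell\in N^1(C)_\RR$ define an endomorphism of $\Lambda_\RR$ by
$$T_C(D_1,\dots,D_\ell)\,\xi=q_*(D_1\cdots D_\ell\cdot p^*\xi).$$

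\begin{lemma}\label{lem-fiber}
Let $C$ be a correspondence of relative dimension one. Let $V$ be a general translate of a $k$-dimensional subvariety of $X$, and let $\widetilde V\to V$ be a resolution. Then $W=\widetilde V\times_XC$, formed using $p$, is a smooth projective variety of dimension $k+1$. If $\nu:W\to C$ is the projection and $f=q\circ\nu$, then
$$f_*\nu^*D=T_C(D)[V]\qquad\text{for all } D\in N^1(C)_\RR.$$
\end{lemma}

\begin{proof}
By transversality, $W$ is smooth of pure dimension $k+1$ and $\nu_*[W]=p^*[V]$. The displayed identity follows from the projection formula.

Choose a dense open subset $X'\subset X$ over which $p$ is smooth with irreducible fibers. Kleiman's Theorem, applied to the components of $C\setminus p^{-1}(X')$, shows that the part of $W$ lying over $X\setminus X'$ has dimension at most $k$. The part lying over $X'$ is therefore dense. It is smooth with irreducible fibers over an open subset of $\widetilde V$, so $W$ is irreducible.
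\end{proof}

\subsection{Examples.}
The following examples illustrate Theorem \ref{main}. They are not used in its proof.

\begin{example}\label{ex-products}
Write a class in $\PP^a\times\PP^b$ as $\sum e_i[\PP^{k-i}\times\PP^i]$. By \cite[Theorem 21]{huh:milnor}, the interior of $\cR$ consists of the positive sequences with $e_i^2>e_{i-1}e_{i+1}$. Hence every sufficiently large multiple of such an integer sequence is the multidegree of an irreducible subvariety, which can be chosen smooth if $2k<a+b$.

A surface class in $(\PP^1)^4$ is given by the degrees $p_{12},p_{13},\dots,p_{34}$ of its six projections to $(\PP^1)^2$. By \cite{HHMWW}, $\cR$ consists of the nonnegative vectors for which $\sqrt{p_{12}p_{34}}$, $\sqrt{p_{13}p_{24}}$ and $\sqrt{p_{14}p_{23}}$ satisfy the triangle inequalities. The class $(1,1,1,1,1,3)$ lies in the interior and is not realizable \cite[\S1]{huh:volume}. Thus the finite exceptional set in Theorem \ref{main}(2) can be nonempty.
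\end{example}

\begin{example}\label{ex-volume}
A {\em realizable volume polynomial} over $\CC$ is a nonnegative rational multiple of $\frac1{k!}(x_1D_1+\dots+x_sD_s)^k$, where the $D_i$ are semiample divisors on a projective variety of dimension $k$. A {\em volume polynomial} is a limit of these \cite{huh:volume}.

Take $X=(\PP^N)^s$ with $N>2k$, and identify a class with the polynomial defined on it by the $s$ hyperplane classes. A common multiple of the $D_i$ defines a morphism to $X$, so the space of volume polynomials is $\cR$. By Theorem \ref{main}, this space is the closure of its interior, and every rational point of the interior is a realizable volume polynomial. More precisely, suppose that $\sum c_ax^a/a!$ is an interior point with all $c_a\in\ZZ$. Then, for every sufficiently large integer $m$, there is a smooth projective $k$-fold with base point free divisors satisfying $D_1^{a_1}\cdots D_s^{a_s}=mc_a$ for all $a$.
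\end{example}

\begin{example}\label{ex-boundary}
In $\PP^2\times\PP^2$, the class $m[\PP^2\times\mathrm{pt}]$ lies on the boundary of $\cR$ and is realizable only for $m=1$. Hence Theorem \ref{main}(2) does not extend to the boundary. Some restriction on $k$ is also necessary in Theorem \ref{main}(3). The classes of smooth subvarieties of codimension two in the Grassmannian $G(3,6)$ lie in a proper subgroup of $\Lambda$ \cite{HRT}.
\end{example}

\section{Constructions of irreducible and smooth representatives}\label{sec-constructions}

The first two constructions in this section give parts (1) and (2) of Theorem \ref{main}. The third gives part (3).

\subsection{Construction 1: Divisors on varieties of dimension $k+1$.}
Call a morphism $f:W\to X$ {\em admissible} if $W$ is a smooth projective variety, $\dim W=\dim f(W)=k+1$, and $f_*:N^1(W)\to\Lambda$ is surjective. Define
$$\cA=\bigcup_{f\ \mathrm{admissible}}f_*\Amp(W).$$
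This is an open cone. Its elements have positive degree, so $0\notin\cA$.

\begin{proposition}\label{prop-divisors}
Every $\xi\in\cA$ lies in an open cone in which all but finitely many integral classes are realizable. In particular, $\cA\subset\Int\cR$.
\end{proposition}

\begin{proof}
By Lemma \ref{lem-lift}(2), it suffices to show that $f_*D$ is realizable when $f$ is admissible and $D$ is very ample. A general member $V\in|D|$ is smooth and irreducible, since $\dim W\geq2$.

Let $W^\circ$ be the preimage of a dense open subset of $f(W)$ over which $f$ is finite. The pairs of distinct points of $W^\circ$ with the same image form a family of dimension at most $k+1$. Each pair imposes two conditions on $|D|$, so the pairs contained in $V$ form a family of dimension at most $k-1$. Since $V$ meets $W^\circ$, the map $f|_V$ is generically injective. Thus $[f(V)]=f_*D$.

The rays through large integral points are dense in an open cone, so $\cA\subset\cR$. Since $\cA$ is open, it lies in the interior.
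\end{proof}

\subsection{Construction 2: Correspondences close to the diagonal.}
The diagonal of $X\times X$ is a fiber of the rational map that sends $(x,ux)$ to $u\in U$. Complete intersections of divisors that are nearly pulled back by this map therefore act nearly as scalars on $\Lambda_\RR$. We require all but one of these divisors to contain the $n$-dimensional subvarieties $Z'_a\times Z_b$. This allows us to vary the operator in every direction by varying the last divisor.

\begin{lemma}\label{lem-diagonal}
For every $\epsilon>0$, there is a correspondence $C$ of relative dimension one with the following properties.
\begin{enumerate}
\item For all $a$ and $b$, some prime divisor $E_{ab}\subset C$ is mapped birationally onto $Z'_a\times Z_b$ by $(p,q)$.
\item There is a class $M\in\Amp(C)$ with $\|T_C(M)-\Id\|<\epsilon$.
\end{enumerate}
\end{lemma}

\begin{proof}
Consider the morphism $X^\circ\times X^\circ\to U$ given by $(x,ux)\mapsto u$. Let $\overline U$ be the closure of $U$ in $\overline G$, and let $Y$ be a resolution of the closure of the graph of this morphism in $X\times X\times\overline U$. Then $Y\to X\times X$ is birational and is an isomorphism over $X^\circ\times X^\circ$. The two projections make $Y$ a correspondence of relative dimension $n$. We also write $h$ for the pull-back of $h$ to $Y$, which is base point free.

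The complement of $X^\circ\times X^\circ$ in $Y$ has dimension less than $2n$. Hence the fiber of $Y\to\overline U$ over a general point $u$ is reduced and irreducible, and maps birationally onto the graph of the automorphism $u$ of $X$. If $e$ is the degree of $\overline U$ with respect to $h$, it follows that
\begin{equation}\label{eq-scalar}
T_Y(h,\dots,h)=e\Id.
\end{equation}

Let $\Gamma\subset Y$ be the reduced union of the strict transforms of the varieties $Z'_a\times Z_b$. Choose a divisor $A$ that is the sum of a very ample divisor and a very ample divisor $A'$ for which $I_\Gamma(A')$ is globally generated. For a positive integer $N$, put $L=Nh+A$. The sections of $I_\Gamma(L)$ generate this sheaf and embed $Y\setminus\Gamma$. Let $C_0$ be the zero scheme of $n-1$ general sections.

By Bertini's Theorem, $C_0\setminus\Gamma$ is smooth and irreducible of dimension $n+1$. Every component of $C_0$ has dimension at least $n+1$, while $\dim\Gamma=n$. Thus $C_0$ is an irreducible, generically reduced complete intersection. It is therefore a variety, and its class is $L^{n-1}$. At a general point of any component of $\Gamma$, the sections of $I_\Gamma(L)$ span the $n$-dimensional conormal space. Our $n-1$ sections have independent differentials there, so $C_0$ is smooth at the generic points of $\Gamma$.

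Let $x\in X$ be a general point, chosen before the sections. Since $k>0$, it lies on none of the $Z'_a$. The fiber of $p:Y\to X$ over $x$ is then a smooth irreducible $n$-fold disjoint from $\Gamma$. The $n-1$ sections cut it transversally in an irreducible curve. Hence $C_0\to X$ is smooth with irreducible fibers over a neighborhood of $x$.

Let $C\to C_0$ be a resolution. It is a correspondence of relative dimension one, and the strict transforms of the components of $\Gamma$ are the divisors required in (1). By the projection formula and \eqref{eq-scalar},
$$T_C\Big(\frac{L}{eN^n}\Big)=\frac1e\,T_Y\Big(h+\frac AN,\dots,h+\frac AN\Big)=\Id+O(1/N).$$
The implied constant depends only on $Y$, $h$ and $A$. Take $N$ large. The pull-back of $L/(eN^n)$ to $C$ is nef, and adding a sufficiently small ample class gives $M$.
\end{proof}

The point of the next proposition is that one correspondence works for all subvarieties of $X$, and hence also for limits of their classes.

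\begin{proposition}\label{prop-inward}
Let $C$ be as in Lemma \ref{lem-diagonal}. Then $T_C(\alpha)\,\xi\in\cA$ for every $\alpha\in\Amp(C)$ and every $\xi\in\cR\setminus\{0\}$.
\end{proposition}

\begin{proof}
The operator $T_C(E_{ab})$ is $\xi\mapsto(Z'_a\cdot\xi)[Z_b]$. These operators span $\End(\Lambda_\RR)$. Therefore
$$\mathcal T=\{T_C(\alpha)\mid\alpha\in\Amp(C)\}$$
is open in $\End(\Lambda_\RR)$.

First suppose that $\xi=[V]$ for a subvariety $V$. Replace $V$ by a general translate and form $f:W\to X$ as in Lemma \ref{lem-fiber}. We claim that $f$ is admissible.

Choose $a$ with $Z'_a\cdot[V]\neq0$. Each map $E_{ab}\to Z'_a\times Z_b$ is an isomorphism over a dense open set. Hence there is a dense open subset $Z''\subset Z'_a$ with the following property: for every $x\in Z''$ and every $b$, the fiber $p^{-1}(x)$ contains a subvariety $S_b$ that $q$ maps birationally onto $Z_b$. The general translate $V$ meets $Z'_a$. It misses $Z'_a\setminus Z''$, which has dimension less than $n-k$. So some point $v\in\widetilde V$ maps to a point $x\in Z''$. Then $\{v\}\times S_b$ is a prime divisor on $W$ with push-forward $[Z_b]$. Consequently $f_*N^1(W)=\Lambda$. Moreover, the irreducible variety $f(W)$ contains the two distinct $k$-folds $Z_1$ and $Z_2$, so it has dimension $k+1$. This proves the claim.

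By Lemma \ref{lem-fiber}, every class in the open set $\mathcal T[V]$ is the push-forward of a nef class on $W$. Lemma \ref{lem-lift}(1) now gives $\mathcal T[V]\subset f_*\Amp(W)\subset\cA$.

Finally, let $\xi\in\cR\setminus\{0\}$ be arbitrary and let $T\in\mathcal T$. Choose a positive multiple $\xi'$ of a realizable class close to $\xi$, and define
$$T'\eta=T\eta+\frac{\deg\eta}{\deg\xi'}\,T(\xi-\xi').$$
If $\xi'$ is close enough to $\xi$, then $T'\in\mathcal T$. Hence $T\xi=T'\xi'\in\cA$.
\end{proof}

\begin{corollary}\label{cor-interior}
We have $\cA=\Int\cR$. Moreover, $\cA$ is dense in $\cR$, and $\cR\setminus\cA$ has measure zero.
\end{corollary}

\begin{proof}
Lemma \ref{lem-diagonal} and Proposition \ref{prop-inward} give invertible operators $T_j\to\Id$ with $T_j(\cR\setminus\{0\})\subset\cA$. In particular, $\cA$ is dense in $\cR$. If $\xi\in\Int\cR$, then $T_j^{-1}\xi\in\cR\setminus\{0\}$ for large $j$, so $\xi\in\cA$. The opposite inclusion is part of Proposition \ref{prop-divisors}.

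Put $\cA_1=\cA\cap\cR_1$. Since $\cR_1$ is compact, there are numbers $\epsilon_j\to0$ such that $T_j(\cR_1\setminus\{0\})\subset(1+\epsilon_j)\cA_1$. Therefore
$$|\det T_j|\,\vol(\cR_1)\leq(1+\epsilon_j)^\rho\vol(\cA_1).$$
Letting $j\to\infty$ gives $\vol(\cR_1\setminus\cA_1)=0$.
\end{proof}

\subsection{Construction 3: Complete intersections.}
The subvarieties $f(V)$ from Construction 1 are usually singular. We will replace $W$ by a much larger variety that is equidimensional over $X$, and cut by many divisors. The next two lemmas are due to Koll\'ar and Voisin \cite{kollar-voisin}. We include proofs of the forms that we use.

\begin{lemma}\label{lem-embedding}
Suppose that $2k<n$. Let $Z$ be a smooth projective variety of dimension $k+d$, and let $\pi:Z\to X$ be a morphism whose fibers all have dimension $k+d-n$. If $D_1,\dots,D_d$ are very ample divisors on $Z$, then $\pi_*(D_1\cdots D_d)$ is smoothly realizable.
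\end{lemma}

\begin{proof}
The intersection $V$ of general members of the systems $|D_i|$ is smooth and irreducible. We count the subschemes of length two contained in fibers of $\pi$.

The reduced ones form a family of dimension at most $2(k+d)-n$. The locus where $d\pi$ has rank $j$ has an image of dimension at most $j$ \cite[III.10.6]{hartshorne}, so it has dimension at most $j+k+d-n$. At each of its points, the directions in the kernel of $d\pi$ form a projective space of dimension $k+d-j-1$. Thus the nonreduced subschemes form a family of dimension at most $2(k+d)-n-1$.

Both dimensions are less than $2d$, and a subscheme of length two imposes two conditions on each $|D_i|$. Hence $V$ contains none of these subschemes, and $\pi|_V$ is a closed embedding.
\end{proof}

\begin{lemma}\label{lem-chain}
Let $Y_m\subset\dots\subset Y_1\subset Y_0=Y$ be smooth projective varieties of positive dimension, each a divisor in the next, and let $j:Y_m\to Y$ be the inclusion. There are a smooth projective variety $Z$, a surjective equidimensional morphism $\psi:Z\to Y$, a morphism $\theta:Z\to Y_m$, and divisors $B_1,\dots,B_s$ on $Z$, where $s=\dim Z-\dim Y_m$, such that
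$$\psi_*(B_1\cdots B_s\cdot\theta^*\beta)=j_*\beta$$
for every cycle class $\beta$ on $Y_m$.
\end{lemma}

\begin{proof}
We use induction on $m$, starting with $Z=Y$ when $m=0$. Let $\psi_1:Z^1\to Y_1$ be the morphism given by the chain ending in $Y_1$, and put $d=\dim Y$. Let $Z$ be the blow-up of $Z^1\times Y$ along the graph of $Z^1\to Y_1\subset Y$, with exceptional divisor $E$. Let $\psi$ be the projection to $Y$.

Outside $E$, a fiber of $\psi$ is an open subset of $Z^1$. Its intersection with $E$ is empty or is a $\PP^{d-1}$-bundle over a fiber of $\psi_1$. The fibers of $\psi_1$ have dimension $\dim Z^1-(d-1)$. Hence every fiber of $\psi$ has dimension $\dim Z^1$.

The class $(-1)^{d-1}E^d$ pushes forward to the class of the graph. We may therefore take for $\theta$ the composite $Z\to Z^1\to Y_m$, and for the $B_i$ the pull-backs of the divisors already chosen on $Z^1$, together with $E$ and $d-1$ copies of $-E$.
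\end{proof}

The divisors $B_i$ are not ample. Replacing them by ample divisors may shrink the lattice of classes that we obtain. The following lemma shows how to avoid this loss.

\begin{lemma}\label{lem-sieve}
Let $N$ be a lattice and let $\mu:N^{s+2}\to\Lambda$ be a symmetric multilinear map. For $\mathbf D\in N_\CC^{s+1}$, write $\Phi_{\mathbf D}=\mu(\,\cdot\,,\mathbf D)$. Let $F,F'\in N$ and $\mathbf B\in N^s$, and put $\mathbf D^0=(F,\mathbf B)$. Suppose that
\begin{enumerate}
\item $\Phi_{\mathbf D^0}:N\to\Lambda$ is surjective, and
\item $\Phi_{(xF+yF',\mathbf B)}:N_\CC\to\Lambda_\CC$ is surjective for all $(x,y)\in\CC^2\setminus\{0\}$.
\end{enumerate}
Then every nonempty open cone in $N_\RR^{s+1}$ contains an integral point $\mathbf D'$ such that $\Phi_{\mathbf D^0+\lambda\mathbf D'}:N\to\Lambda$ is surjective for infinitely many positive integers $\lambda$.
\end{lemma}

\begin{proof}
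Let $\Sigma\subset N_\CC^{s+1}$ be the closed set where $\Phi_{\mathbf D}$ is not surjective over $\CC$. It does not contain $\mathbf D^0$. It is stable under permuting the $s+1$ entries and under scaling them separately.

Suppose that $\Sigma$ has a component of codimension one. Its equation $Q$ is homogeneous in each entry. After permuting the entries, we may assume that $Q$ has positive degree in the first. Then the binary form $Q(xF+yF',\mathbf B)$ vanishes at some $(x,y)\neq0$, contrary to (2). Thus $\Sigma$ has codimension at least two.

The vectors $\mathbf D'$ for which the line $\mathbf D^0+\CC\mathbf D'$ meets $\Sigma$ therefore lie in a proper Zariski closed subset. The integral points of an open cone are Zariski dense, so we can choose $\mathbf D'$ in the given cone such that this line misses $\Sigma$. The $\rho\times\rho$ minors of $\Phi_{\mathbf D^0+\lambda\mathbf D'}$ are then polynomials in $\ZZ[\lambda]$ with no common complex zero. The ideal that they generate contains a positive integer $c$.

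For every integer $\lambda$, each of these minors annihilates the cokernel of $\Phi_{\mathbf D^0+\lambda\mathbf D'}:N\to\Lambda$, and hence so does $c$. If $c$ divides $\lambda$, then this map is congruent to $\Phi_{\mathbf D^0}$ modulo $c$. By (1), it is surjective modulo $c$. Its cokernel is therefore zero.
\end{proof}

\begin{proposition}\label{prop-smooth}
Suppose that $2k<n$. Every $\xi\in\cA$ lies in an open cone in which all but finitely many integral classes are smoothly realizable.
\end{proposition}

\begin{proof}
Choose an admissible morphism $f:W\to X$ with $\xi\in f_*\Amp(W)$.

\smallskip
{\em Step 1: A pencil.} Choose smooth prime divisors $E_1,\dots,E_\rho$ on $W$ whose push-forwards span $\Lambda_\RR$. Blow up $W\times\PP^1$ along $E_1\times\{0\}$. The strict transform of $W\times\{0\}$ is again isomorphic to $W$. Blow up the copy of $E_2$ in it, and continue through $E_\rho$. Then do the same over $\infty\in\PP^1$.

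Let $W'$ be the resulting smooth variety, with projection $b:W'\to W$, and put $f'=f\circ b$. For $t\in\PP^1$, let $F_t\cong W$ be the strict transform of $W\times\{t\}$. The divisor $F_1$ is a full fiber over $\PP^1$, so it is nef. We have
\begin{equation}\label{eq-pencil}
f'_*(b^*D\cdot F_t)=f_*D\qquad\text{for all } D\in N^1(W)_\RR.
\end{equation}
The total transform of the $i$-th exceptional divisor over $0$ restricts to $E_i$ on $F_0$ and is disjoint from $F_\infty$. The same holds with $0$ and $\infty$ exchanged. Hence, for every $(x,y)\in\CC^2\setminus\{0\}$, the map
\begin{equation}\label{eq-onto}
N^1(W')_\CC\to\Lambda_\CC,\qquad D\mapsto f'_*\big(D\cdot(xF_0+yF_\infty)\big)
\end{equation}
is surjective.

\smallskip
{\em Step 2: An equidimensional morphism.} Let $G$ act on $W'\times\overline G\times X$ through the last two factors. Let $Y$ be an equivariant resolution of the closure of
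$$\{(w,g,g\cdot f'(w))\mid w\in W',\ g\in G\}.$$
Denote the three projections by $\sigma:Y\to W'$, $\phi:Y\to\overline G$ and $q:Y\to X$. Then $\phi^{-1}(G)\cong W'\times G$. The morphism $q$ is equivariant, so it is equidimensional.

Put $m=\dim G$. For $i<m$, let $Y_i$ be the preimage under $\phi$ of the intersection of the first $i$ of $m-1$ general members of $|h|$. These are smooth varieties by Bertini's Theorem. Choose a point $g\in G$ on the curve $\phi(Y_{m-1})$, and put $Y_m=\phi^{-1}(g)\cong W'$. The restriction of $q$ to $Y_m$ is $g\circ f'$.

Apply Lemma \ref{lem-chain} to this chain, obtaining $Z$, $\psi$, $\theta$ and $\mathbf B=(B_1,\dots,B_s)$. The morphism $\pi=q\circ\psi:Z\to X$ is equidimensional, and $\dim Z=k+s+2$. Define
$$\mu:N^1(Z)^{s+2}\to\Lambda,\qquad\mu(D_0,\dots,D_{s+1})=\pi_*(D_0\cdots D_{s+1}).$$
For divisors $D,D'$ on $W'$, we have $\mu(\theta^*D,\theta^*D',\mathbf B)=f'_*(D\cdot D')$. By \eqref{eq-pencil} and \eqref{eq-onto}, the hypotheses of Lemma \ref{lem-sieve} hold with $F=\theta^*F_0$ and $F'=\theta^*F_\infty$.

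\smallskip
{\em Step 3: The choice of divisors.} Let $\Omega$ be the set of $\mathbf D\in N^1(Z)_\RR^{s+1}$ such that $\Phi_{\mathbf D}$ is surjective over $\RR$ and $\xi\in\Phi_{\mathbf D}(\Amp(Z))$. This is a cone. It is open, because near a surjective linear map one can choose right inverses continuously.

Fix an ample divisor $A$ on $Z$. Let $\mathbf D^+$ be the $(s+1)$-tuple of nef divisors consisting of $\psi^*\sigma^*F_1$, of $m$ copies of $\psi^*\phi^*h$, and of $\dim Z-\dim Y$ copies of $A$. The product of the copies of $A$ pushes forward to a positive multiple of $[Y]$. The class $\phi^*h^m$ is represented by a nonempty finite union of fibers $W'\times\{g\}$ with $g\in G$. So \eqref{eq-pencil} gives a constant $c>0$ such that
$$\Phi_{\mathbf D^+}(\psi^*\sigma^*b^*D)=c\,f_*D\qquad\text{for all } D\in N^1(W)_\RR.$$
Thus $\Phi_{\mathbf D^+}$ is surjective, and $\Phi_{\mathbf D^+}(\Nef(Z))$ contains the open neighborhood $f_*\Amp(W)$ of $\xi$. By Lemma \ref{lem-lift}(1), $\mathbf D^+\in\Omega$. Since $\mathbf D^+$ is a limit of tuples of ample classes, the open cone $\Omega\cap\Amp(Z)^{s+1}$ is nonempty.

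Choose $\mathbf D'$ in this cone by Lemma \ref{lem-sieve}. For a suitable large integer $\lambda$, the tuple $\mathbf D=\mathbf D^0+\lambda\mathbf D'$ lies in $\Omega$, has very ample entries, and satisfies $\Phi_{\mathbf D}(N^1(Z))=\Lambda$. By Lemma \ref{lem-lift}(2), all but finitely many integral classes in an open cone around $\xi$ have the form $\Phi_{\mathbf D}(D_0)$ with $D_0$ very ample. These classes are smoothly realizable by Lemma \ref{lem-embedding}.
\end{proof}

The results stated in the introduction now follow.

\begin{proof}[Proof of Theorem \ref{main}]
Part (1) is contained in Corollary \ref{cor-interior}. The same corollary shows that $K\setminus\{0\}\subset\cA$. The intersection of $K$ with the unit sphere is compact, so finitely many of the open cones given by Proposition \ref{prop-divisors} cover $K\setminus\{0\}$. This proves (2). Using Proposition \ref{prop-smooth} in the same way proves (3).
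\end{proof}

\begin{proof}[Proof of Corollary \ref{cor-count}]
By Theorem \ref{main}(1), the compact set $\cR_1$ has positive volume and its boundary has measure zero. Hence $d\cR_1$ contains $(1+o(1))\vol(\cR_1)d^\rho$ points of $\Lambda$. This bounds the number of realizable classes of degree at most $d$ from above.

Given $\epsilon>0$, take a finite union of closed cubes in the slice $\Int\cR\cap\{\deg=1\}$ whose cone $K$ satisfies $\vol(K\cap\cR_1)>\vol(\cR_1)-\epsilon$. For large $d$, the cone $K$ contains at least $(\vol(\cR_1)-2\epsilon)d^\rho$ integral classes of degree at most $d$. By Theorem \ref{main}, all but a bounded number of them are realizable, and smoothly realizable if $2k<n$. Letting $\epsilon\to0$ completes the proof.
\end{proof}

\end{document}
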